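\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Zar}{\mathrm{Zar}}
\newcommand{\Kb}{\overline{K}}
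\begin{document}
\title[Zero-cycles and Hodge-Witt reduction]{Zero-cycles over $p$-adic fields and Hodge-Witt reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the kernel of the mod $p$ cycle class map on zero-cycles of a smooth projective variety with good reduction, as the base field runs through all finite extensions of a $p$-adic field. Our main result is a dichotomy, valid in every dimension and governed by the special fibre $Y$. If $H^{2}(Y,W\cO_{Y})$ is not finitely generated, the dimension of the kernel grows linearly with the ramification index. If it is finitely generated, then under a torsion-freeness hypothesis the dimension is bounded in terms of the residue degree, and bounded outright when $Y$ is Hodge-Witt. In particular, the mod $p$ Albanese kernel of a $g$-dimensional abelian variety with good reduction is uniformly bounded if and only if the reduction has $p$-rank at least $g-1$. We also show that one surface supports the zero-cycles, up to a divisible group, over all finite extensions at once.
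\end{abstract}
\maketitle

\section{Introduction}
In this paper we measure the failure of the Brauer group to detect zero-cycles modulo $p$ on a variety with good reduction over a $p$-adic field, uniformly in the base field. The answer is given by the de Rham-Witt cohomology of the special fibre.

Let $K$ be a finite extension of $\QQ_{p}$ with residue field $k$. Let $\cX$ be a smooth projective $\cO_{K}$-scheme with geometrically connected fibres of dimension $d\geq 2$, with generic fibre $X$ and special fibre $Y$. For a finite extension $L/K$ and a prime $\ell$, consider the cycle class map
\begin{equation*}
\CH_{0}(X_{L})/\ell\rightarrow H^{2d}(X_{L},\mu_{\ell}^{\otimes d})\,.
\end{equation*}
By Poincar\'{e} and Tate duality, its kernel is the left kernel of the Brauer-Manin pairing with $\Br(X_{L})[\ell]$. Determining this kernel is one of the basic problems on zero-cycles over local fields, see \cite{CT95} and \cite{EW16}. It vanishes for $\ell\neq p$ by Saito-Sato \cite{SS10}. For $\ell=p$ the same authors determined the image \cite{SS14} and left the kernel open. We write $\kappa(L)$ for the dimension of the kernel when $\ell=p$, and $f_{L}$ for the residue degree of $L$ over $\QQ_{p}$.

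Recall that $Y$ is \emph{Hodge-Witt} if all $H^{j}(Y,W\Omega^{i}_{Y})$ are finitely generated over $W(k)$. Our sharper upper bounds use the following hypothesis, which holds for example for abelian schemes:
\begin{itemize}
\item[(T)] all $H^{j}(\cX,\cO_{\cX})$ are torsion-free, and $\NS(Y_{\overline{k}})$ has no $p$-torsion.
\end{itemize}

\begin{thm}\label{intro main}(= Theorem \ref{main})
There are constants $a,c>0$, depending only on $\cX$, such that the following holds for all finite extensions $L/K$.
\begin{enumerate}[a)]
\item We have $\kappa(L)\leq c[L:\QQ_{p}]$. If $H^{2}(Y,W\cO_{Y})$ is not finitely generated and $\mu_{p}\subset L$, then $\kappa(L)\geq a[L:\QQ_{p}]-cf_{L}$.
\item Assume {\rm(T)}. If $H^{2}(Y,W\cO_{Y})$ is finitely generated then $\kappa(L)\leq cf_{L}$. If $Y$ is Hodge-Witt then $\kappa(L)\leq c$.
\end{enumerate}
\end{thm}

So under (T), the ratio $\kappa(L)/f_{L}$ is bounded exactly when the formal Brauer group of $Y$ has finite height. For surfaces satisfying (T) and for abelian schemes, $\kappa(L)$ is bounded exactly when $Y$ is Hodge-Witt. Writing $T(X_{L})$ for the kernel of the Albanese map on zero-cycles of degree zero, we deduce:

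\begin{cor}\label{intro abelian}(= Corollary \ref{abelian})
Let $A/K$ be an abelian variety of dimension $g\geq 2$ with good reduction. The following are equivalent: the order of $T(A_{L})/p$ is bounded for $L/K$ finite; $T(A_{E})/p$ is finite for every algebraic extension $E/K$; the reduction of $A$ has $p$-rank at least $g-1$.
\end{cor}

Even when the groups grow, their support does not:

\begin{thm}\label{intro surface}(= Theorem \ref{surface})
There is a smooth projective surface $S\subset X$ such that $\CH_{0}(S_{L})\rightarrow\CH_{0}(X_{L})$ has divisible cokernel for every finite extension $L/K$.
\end{thm}

\begin{rem}
\
\begin{enumerate}[(i)]
\item The closest earlier results concern products of curves, and are proved with Somekawa $K$-groups. Raskind-Spiess \cite{RS00} treat Jacobians with ordinary reduction, and Gazaki-Leal \cite{GL} treat products of elliptic curves of which at most one has supersingular reduction. Corollary \ref{intro abelian} shows that the behaviour changes as soon as there are two supersingular factors, a case raised in \cite[Question 4.11]{GH}. The recent preprint \cite{NG26} gives products of two elliptic curves with non-injective Galois symbol, both supersingular and ordinary. So one should expect boundedness, rather than vanishing, in Theorem \ref{intro main}\,b).
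\item Our statements are about dimensions, and we do not compute the kernel. For $d\geq 3$, if $H^{2}(Y,W\cO_{Y})$ is finitely generated but $Y$ is not Hodge-Witt, we do not know whether the factor $f_{L}$ in b) is needed.
\end{enumerate}
\end{rem}

We close with a word on the methods and their origins. The comparison of one-cycles on $\cX$ with the top Milnor $K$-cohomology of the thickenings of $Y$ was proposed by Kerz-Esnault-Wittenberg \cite{KEW16}, and surjectivity of the restriction map is due to L\"{u}ders \cite{Lud19}. Upper bounds require a map in the opposite direction, which we construct in \S\ref{symbols} from the flag presentation of Kato-Saito \cite{KS86}. In \S\ref{vanishing} the Bloch-Kato filtration \cite{BK86} and Sato's duality \cite{Sat07} turn $\kappa(L)$ into an invariant of weight one. It is bounded from above in \S\ref{formal} by means of the Artin-Mazur formal groups, and from below in \S\ref{infinite}. The symbols used in \S\ref{infinite} are those of Kato's refined Swan conductor \cite{Kat89}, applied to the Brauer-Manin pairing by Bright-Newton \cite{BN23}. The link between $H^{2}(Y,W\cO_{Y})$ and non-closed one-forms goes back to Nygaard \cite{Nyg79}, and its role in the deformation theory of Chow groups to Stienstra \cite{Sti85}.

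\subsection{Conventions}
For $L/K$ finite with maximal ideal $\fm_{L}$ and residue field $k_{L}$, put $\cX_{L}=\cX\otimes\cO_{L}$ and $Y_{L}=Y\otimes k_{L}$. ``Bounded'' and $O(\cdot)$ refer to constants independent of $L$, and $\dim$ of a group means $\dim_{\mathbb{F}_{p}}$. Cohomology is \'{e}tale unless stated otherwise. For a field $F$ we put $\sK_{n}(F)=K_{n}^{\mathrm{Mil}}(F)/p$.

\section{Local symbols with values in zero-cycles}\label{symbols}

In this section we work over $K$. The result will be applied to every $\cX_{L}$.

\begin{defn}
A \emph{model} of dimension $n$ is an integral scheme $Z$, finite over $\cX$ and flat over $\cO_{K}$, with $\dim Z_{K}=n$. A \emph{flag} in $Z$ is a sequence $(z_{0},\ldots,z_{j})$ of points of $Z_{k}$, where $z_{i}$ has closure of dimension $i$ and is a specialisation of $z_{i+1}$. It is \emph{complete} if $j=n$. A \emph{place} of $Z$ is the valuation $v$ of $K(Z)$ given by a generic point of the special fibre of the normalisation of $Z$.
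\end{defn}

We normalise $|p|_{v}=1/p$. An element $u$ of the completion $K(Z)_{v}$ with $|u-1|_{v}<p^{-2}$ is a $p$-th power. A horizontal prime divisor $D\subset Z$ is a model of dimension $n-1$, and we write $\partial_{D}$ for the tame symbol (defined through the normalisation if $Z$ is not normal). We use freely that tame symbols form a complex and commute with norms \cite{Kat86}, \cite{Ros96}.

\begin{lemma}\label{approximation}
Let $F=K(Z)$, let $\Sigma$ be a non-empty set of places of $Z$ and let $U=\{u\in F : |u-1|_{v}\leq p^{-3}\text{ for all }v\in\Sigma\}$. For $n\geq 1$ the map $\sK_{n}(F)\rightarrow\bigoplus_{v\in\Sigma}\sK_{n}(F_{v})$ is surjective with kernel $\{U\}\cdot\sK_{n-1}(F)$.
\end{lemma}
\begin{proof}
Weak approximation gives $F^{\ast}/UF^{\ast p}=\bigoplus_{v}\sK_{1}(F_{v})$. It therefore suffices to check two kinds of relation in $\sK_{\ast}(F)/(U)$: the Steinberg relations of each $F_{v}$, and $\{x,x'\}=0$ for $x\in\sK_{1}(F_{v})$, $x'\in\sK_{1}(F_{v'})$, $v\neq v'$. Both have the form $\{c,1-c\}=0$ with $c\in F$. For the first, approximate the given element of $F_{v}$ at $v$. For the second, take $c$ close to $p^{pN}x$ at $v$ and $1-c$ close to $p^{pN}x'$ at $v'$, with $N\gg0$. At the remaining places take $c$ close to $p^{pN}$, so that $c$ and $1-c$ are $p$-th powers there.
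\end{proof}

\begin{prop}\label{local symbols}
There are homomorphisms $\varphi_{Z,P}:\sK_{n}(K(Z))\rightarrow\CH_{0}(X)/p$, for all models $Z$ of dimension $n$ and complete flags $P=(z_{0},\ldots,z_{n})$, with values in the image of $\CH_{0}(Z_{K})$ and with the following properties.
\begin{enumerate}[(1)]
\item If $n=0$ then $\varphi_{Z,P}(1)$ is the pushforward of the point $Z_{K}$.
\item $\varphi_{Z,P}(\alpha)=0$ if $\alpha$ vanishes in $\sK_{n}(K(Z)_{v})$ for all places $v$ centred at $z_{n}$.
\item For $n\geq1$ and a flag $Q=(z_{0},\ldots,z_{n-1})$ we have
\begin{equation*}
\sum_{z_{n}}\varphi_{Z,(Q,z_{n})}(\alpha)=\sum_{D\ni z_{n-1}}\varphi_{D,Q}(\partial_{D}\alpha)\,,
\end{equation*}
where $D$ runs through horizontal prime divisors.
\item If $Z'\rightarrow Z$ is finite surjective then $\varphi_{Z,P}(N\alpha)=\sum_{P'\mapsto P}\varphi_{Z',P'}(\alpha)$.
\item Let $0\leq i<n$ and fix the $z_{j}$ with $j\neq i$. Then $\varphi_{Z,P}(\alpha)=0$ for almost all $z_{i}$, and $\sum_{z_{i}}\varphi_{Z,P}(\alpha)=0$.
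\end{enumerate}
\end{prop}

We argue by induction on $n$. A model of dimension $0$ is local, and (1) is the definition. Let $n\geq1$ and assume the proposition in smaller dimensions. Let $Z$ be normal with function field $F$, and let $S_{Q}(\alpha)$ denote the right hand side of (3). Fix $z_{0},\ldots,z_{n-2}$ and write $S_{y}$ for $S_{(z_{0},\ldots,z_{n-2},y)}$. Then
\begin{equation}\label{reciprocity}
\sum_{y}S_{y}(\alpha)=0\,.
\end{equation}
Indeed, for $n=1$ the sum is a principal divisor on $Z_{K}$. For $n\geq 2$ apply (3) to each $D$ and use $\partial\circ\partial=0$. We will also use the following observation.
\begin{itemize}
\item[($\ast$)] If one entry of a symbol $\alpha$ is a unit along $D$ and a $p$-th power in $K(D)_{v}$, then $\partial_{D}\alpha$ vanishes in $\sK_{n-1}(K(D)_{v})$.
\end{itemize}

\begin{lemma}\label{rigidity}
Let $\Sigma$ be the set of generic points of $Z_{k}$ specialising to $y$. If $\alpha$ vanishes in $\sK_{n}(F_{v})$ for all $v\in\Sigma$, then $S_{y}(\alpha)=0$.
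\end{lemma}
\begin{proof}
By Lemma \ref{approximation} we may assume that $\alpha$ is a symbol with first entry $u\in U$.

Let $n=1$. Choose $h\in\cO_{Z,y}$ outside the minimal primes of $p$ with $h(u-1)\in p^{3}\cO_{Z,y}$, and put $g=uh$. The rings $\cO_{Z,y}/g$ and $\cO_{Z,y}/h$ are finite over $\cO_{K}$, so they define Cartier divisors $D_{g}$, $D_{h}$ on $Z$, and $S_{y}(u)$ is the class of $(D_{g}-D_{h})_{K}$. As $g\equiv h$ modulo $p^{3}$, the line bundle $\cO(D_{g}-D_{h})$ is trivial modulo $p^{3}$. On the $p$-adic completion of $Z$ it thus comes from $H^{1}(1+p^{3}\cO)$. The $p$-th power map $1+p^{2}\cO\rightarrow1+p^{3}\cO$ is an isomorphism. By Grothendieck's existence theorem the line bundle is a $p$-th power on $Z$, and $S_{y}(u)=0$.

Now let $n\geq2$ and $\alpha=\{u,b,c_{3},\ldots,c_{n}\}$. We shall modify $\alpha$, without changing $S_{y}(\alpha)$, until all other terms of \eqref{reciprocity} vanish. All divisors are taken on the spectrum of the three-dimensional normal local ring $R=\cO_{Z,z_{n-2}}$. The letter $y'$ denotes a height two prime of $R$ which contains $p$ and is different from $y$.

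\emph{Step 1.} Call two functions disjoint if their divisors have no horizontal component in common. We reduce to the case where $u$ and $b$ are disjoint. Writing $u$ as a product of two elements of $U$ by weak approximation, we may assume that $\ord_{D}u$ is zero or prime to $p$ for each horizontal component $D$ of $\mathrm{div}(b)$. Let $G\subset F^{\ast}$ be the group of those $c$ for which $\{u,c\}$ is a sum of symbols $\{u',c'\}$ with $u'\in U$ disjoint from $c'$. It contains all $p$-th powers and all functions disjoint from $u$.

Let $\Pi$ be a set of horizontal zeros of $u$. By approximation in the Krull domain $R[1/p]$ there is $c=c_{\Pi}$ which has the same order as $u$ along $\Pi$ and along the poles of $u$, has order $0$ along the other zeros of $u$, and has no further horizontal poles. We have
\begin{equation*}
\{u,c\}=\{u+p^{pN}c,-c/u\}\quad\text{in }\sK_{2}(F)\,,
\end{equation*}
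and $u+p^{pN}c\in U$ for $N\gg0$. Along a horizontal zero or pole of $c/u$, one of $u,c$ is a unit and the other vanishes, so $u+p^{pN}c$ is a unit. Hence $c_{\Pi}\in G$. For a zero $D$ of $u$, the element $c_{\{D\}}/c_{\emptyset}$ of $G$ has order $\ord_{D}u$ along $D$ and order $0$ along the other horizontal components of $\mathrm{div}(u)$. Replacing $u$ by $u^{-1}$ gives the same for poles. Multiplying $b$ by powers of these elements and by a $p$-th power makes it disjoint from $u$. Thus $b\in G$, as required.

\emph{Step 2.} Write $b=\beta_{1}/\beta_{2}$ with $\beta_{i}\in R$ disjoint from $u$. Put $\beta=\beta_{1}\beta_{2}$ and let $D_{1},\ldots,D_{r}$ be its horizontal zeros. Let $\mathcal{W}$ be the finite set consisting of the vertical prime divisors not in $\Sigma$, and of the places of the $D_{j}$ centred at some $y'$. We reduce to the case where $u$ is regular along the $D_{j}$ and $|u-1|_{v}\leq p^{-3}$ for all $v\in\Sigma\cup\mathcal{W}$.

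Since $u$ is a unit along the $D_{j}$, weak approximation in the $K(D_{j})$ and then in $F$ gives $x,s\in R$, with $s$ non-zero on each $D_{j}$, such that $|u(1+p^{3}x/s)-1|_{v}\leq p^{-3}$ for $v\in\mathcal{W}$. Semi-localise $R$ at $y$ and finitely many $y'$ so as to retain the centres of all $v\in\mathcal{W}$, and let $J$ be the intersection of the corresponding primes. Then $J$ is comaximal with $\fm_{y}$, so we can choose $s'\equiv s$ modulo $J^{N}$ with $s'\equiv1$ modulo $\fm_{y}$. For $N\gg0$ the inequalities persist for $w=1+p^{3}x/s'$, and $w$ is regular along each $D_{j}$, because $D_{j}$ contains $y$ or some $y'$. As $w\in1+p^{3}\cO_{Z,y}$, replacing $u$ by $uw$ does not change $S_{y}(\alpha)$, by ($\ast$) and (2).

\emph{Step 3.} Put $a=(u-1)/p^{3}$. It has no vertical poles, so the set $\mathcal{T}$ of $y'$ with $a\notin\cO_{Z,y'}$ is finite. Let $v$ be a place of a horizontal prime divisor $D$, centred at some $y'$. Call $v$ \emph{bad} if $a$ has a pole along $D$ or $|a|_{v}\geq p$; then $y'\in\mathcal{T}$. We claim that there are $\theta<1$ and $\varepsilon>0$ such that
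\begin{equation}\label{estimates}
|\fm_{y'}|_{v}\leq\theta\quad\text{and}\quad|\beta|_{v}\geq\varepsilon\quad\text{for all bad }v\,.
\end{equation}
Fix $y'\in\mathcal{T}$ and put $A=\cO_{Z,y'}$. Choose $h\in A$ outside the minimal primes of $p$ with $ha\in A$. Then $|h|_{v}\leq1/p$ for bad $v$, and $(h,p)$ contains a power of $\fm_{y'}$. This gives $\theta$.

For $\varepsilon$, note that $B=A[1/(pa)]$ maps to the valuation ring of every bad $v$ centred at $y'$. Suppose that $\mathfrak{q}\subset\mathfrak{n}$ are primes of $B$ with $\beta\in\mathfrak{q}$ and $p\in\mathfrak{n}\setminus\mathfrak{q}$. Then $\mathfrak{q}\cap A$ defines some $D_{j}$. As $a$ is regular along $D_{j}$, it must be a unit there, and $B/\mathfrak{q}\subset K(D_{j})$. A valuation ring of $K(D_{j})$ dominating $(B/\mathfrak{q})_{\mathfrak{n}}$ is a place of $D_{j}$ centred at $y'$ with $|a|\geq p$, contrary to Step 2. Hence every prime of $(1+pB)^{-1}B$ containing $\beta$ contains $p$. So $\beta$ divides some $p^{m}$ in this ring, and we take $\varepsilon=p^{-m}$.

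\emph{Step 4.} In the semi-local ring at $\{y\}\cup\mathcal{T}$, choose $\beta_{i}'$ congruent to $1$ modulo $\fm_{y}^{N}$ and to $\beta_{i}$ modulo $\fm_{y'}^{N}$ for $y'\in\mathcal{T}$. Put $b'=b\beta_{2}'/\beta_{1}'$ and $\alpha'=\{u,b',c_{3},\ldots,c_{n}\}$, with $N\gg0$. Only the finitely many zeros and poles of $u,c_{3},\ldots,c_{n}$ can contribute to $S_{y}(\alpha'-\alpha)$. At their places over $y$, the unit $\beta_{2}'/\beta_{1}'$ is a $p$-th power. So $S_{y}(\alpha')=S_{y}(\alpha)$.

Let $v$ be a place of some $D$ centred at some $y'$. If $v$ is not bad then $u$ is a unit along $D$ and $|u-1|_{v}<p^{-2}$. If $v$ is bad then, by \eqref{estimates}, $b'$ is a unit along $D$ and $|b'-1|_{v}\leq\theta^{N}/\varepsilon<p^{-2}$. By ($\ast$) and (2) we get $S_{y'}(\alpha')=0$ for all $y'$, and \eqref{reciprocity} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local symbols}]
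Let $Z$ be normal and $P=(Q,\eta)$. By Lemma \ref{approximation} there is an $\alpha_{\eta}$ which agrees with $\alpha$ at the place $\eta$ and vanishes at all other places of $Z$. Put $\varphi_{Z,P}(\alpha)=S_{Q}(\alpha_{\eta})$. Lemma \ref{rigidity} shows that this is well-defined and satisfies (2) and (3). Property (5) follows from the induction hypothesis if $i<n-1$. If $i=n-1$ it is \eqref{reciprocity} for $\alpha_{\eta}$, in which the terms with $y\notin\overline{\{\eta\}}$ vanish by Lemma \ref{rigidity}.

If $Z'\rightarrow Z$ is finite surjective, then (4) in dimension $n-1$ gives $S_{Q}(N\alpha)=\sum_{Q'\mapsto Q}S_{Q'}(\alpha)$. For $Z$ and $Z'$ normal, apply this to $\sum_{\eta'\mapsto\eta}\alpha_{\eta'}$. Since the norm of an element is locally the sum of its local norms, we obtain (4). For general $Z$ we define $\varphi_{Z,P}$ by (4) applied to the normalisation. The same identity then gives (3), and the other properties are inherited.
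\end{proof}

\subsection{Top cohomology of the special fibre}\label{top}
\ \par

Let $\mathcal{F}$ be a Zariski sheaf on $Y$ and let $\eta$ be the generic point. A complete flag $P$ in $\cX$ defines a composite of boundary maps
\begin{equation*}
[P,-]:\mathcal{F}_{\eta}\rightarrow H^{1}_{z_{d-1}}(\mathcal{F})\rightarrow\cdots\rightarrow H^{d}_{z_{0}}(\mathcal{F})\rightarrow H^{d}_{\Zar}(Y,\mathcal{F})\,.
\end{equation*}
By the coniveau spectral sequence and Grothendieck's vanishing theorem, $H^{d}_{\Zar}(Y,\mathcal{F})$ is the cokernel of $\bigoplus H^{d-1}_{z_{1}}\rightarrow\bigoplus H^{d}_{z_{0}}$. For $x$ of codimension $m\geq2$, the same applies to $H^{m}_{x}(\mathcal{F})$, which is the top cohomology of the punctured local scheme. For $m=1$ we have $H^{1}_{x}(\mathcal{F})=\mathrm{coker}(\mathcal{F}_{x}\rightarrow\mathcal{F}_{\eta})$ (compare \cite[\S1.6]{KS86}). So the classes $[P,\alpha]$ generate $H^{d}_{\Zar}(Y,\mathcal{F})$. A family of homomorphisms on $\mathcal{F}_{\eta}$ indexed by $P$ descends to this group if it kills $\mathcal{F}_{z_{d-1}}$ and satisfies (5). In particular, a map of sheaves which is onto at $\eta$ is onto on $H^{d}_{\Zar}$.

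Let $\widehat{F}$ be the completion of $K(X)$ at $\eta$. Let $\cM$ be the subsheaf of the constant sheaf $\sK_{d}(\widehat{F})$ on $Y_{\Zar}$ whose stalk at $y$ is generated by the symbols with entries in $\cO_{\cX,y}[1/p]^{\ast}$.

\begin{prop}\label{psi}
There is a surjection $\psi:H^{d}_{\Zar}(Y,\cM)\rightarrow\CH_{0}(X)/p$ with $\psi[P,\alpha]=\varphi_{\cX,P}(\alpha)$.
\end{prop}
\begin{proof}
By (2), $\varphi_{\cX,P}$ is defined on $\cM_{\eta}=\sK_{d}(\widehat{F})$, and by (3) it kills $\cM_{z_{d-1}}$. So $\psi$ exists by (5). We show by descending induction on $j$ that its image contains all $\varphi_{Z,Q}(\gamma)$ for closed models $Z\subset\cX$ of dimension $j$. The case $j=d$ is clear, and $j=0$ is the assertion.

Let $j<d$ and $A=\cO_{\cX,z_{j}}$. The Gersten complexes for Milnor $K$-theory of $A$ and of $A\otimes k$ are exact in positive degrees, by \cite[Theorem 1.1]{Lud24} and \cite[Theorem 6.1]{Ros96}. Hence so is that of $A[1/p]$. The generic point of $Z$ is a closed point of $\mathrm{Spec}\,A[1/p]$, of codimension $d-j>0$. So $\gamma$ is the boundary of a finite family $(\gamma_{Z'})$, on models $Z'\subset\cX$ of dimension $j+1$ through $z_{j}$. By (3), $\varphi_{Z,Q}(\gamma)=\sum_{Z'}\sum_{z_{j+1}}\varphi_{Z',(Q,z_{j+1})}(\gamma_{Z'})$.
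\end{proof}

\section{Zero-cycles and $p$-adic vanishing cycles}\label{vanishing}

Let $L$ contain a primitive $p$-th root of unity $\zeta$, which we use to identify Tate twists. Let $t$ be a uniformiser of $L$, $v_{L}$ the normalised valuation, $\lambda=\zeta-1$ and $e'=v_{L}(\lambda^{p})$. Let $i$ and $j$ be the inclusions of $Y_{L}$ and $X_{L}$ in $\cX_{L}$, and put $M^{q}=i^{\ast}R^{q}j_{\ast}\mu_{p}^{\otimes q}$. We write $\Omega^{q}$ for $\Omega^{q}_{Y_{L}}$ and $Z^{q}$ for the closed forms. From now on $\widehat{F}$, $\cM$ and $\psi$ refer to $\cX_{L}$.

\subsection{The Bloch-Kato filtration}\label{BK}
\ \par

We recall \cite[Corollary 1.4.1, \S4, \S5]{BK86}. For $m\geq1$, let $U^{m}M^{q}$ be generated by the symbols with first entry in $1+t^{m}\cO$. The product of $U^{m}M^{1}$ and $U^{m'}M^{1}$ lies in $U^{m+m'}M^{2}$. We have $\gr^{0}M^{q}=\Omega^{q}_{\log}\oplus\Omega^{q-1}_{\log}$ and $U^{e'}M^{q}=0$. For $m\geq 1$ there are surjections $\rho_{m}:\Omega^{q-1}\oplus\Omega^{q-2}\rightarrow\gr^{m}M^{q}$, which send $a\,d\log b_{1}\wedge d\log b_{2}\wedge\cdots$ to
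\begin{equation*}
\{1+t^{m}\tilde{a},\tilde{b}_{1},\ldots,\tilde{b}_{q-1}\}\quad\text{and}\quad\{1+t^{m}\tilde{a},\tilde{b}_{1},\ldots,\tilde{b}_{q-2},t\}
\end{equation*}
on the two summands. For $0<m<e'$ they identify $\gr^{m}M^{q}$ with $\Omega^{q-1}$ if $p\nmid m$, and with $\Omega^{q-1}/Z^{q-1}\oplus\Omega^{q-2}/Z^{q-2}$ if $p\mid m$. The same description holds for $\sK_{q}(\widehat{F})$, except at the last step: there $U^{e'+1}=0$, and $\rho_{e'}$, formed with $\lambda^{p}$ in place of $t^{e'}$, factors through the cokernels of $C^{-1}-1:\Omega^{r}\rightarrow\Omega^{r}/d\Omega^{r-1}$ for $r=q-1,q-2$.

Give $\cM$ the filtration induced from $\sK_{d}(\widehat{F})$. By \S\ref{top} we get surjections
\begin{equation}\label{graded}
\begin{aligned}
H^{d}(Y_{L},\Omega^{d-1}\oplus\Omega^{d-2})&\twoheadrightarrow H^{d}_{\Zar}(Y_{L},\gr^{m}\cM)\quad(0<m\leq e')\,,\\
\CH_{0}(Y_{L})/p&\twoheadrightarrow H^{d}_{\Zar}(Y_{L},\gr^{0}\cM)\,.
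\end{aligned}
\end{equation}
The second one uses $H^{d}_{\Zar}(Y_{L},\mathcal{K}^{\mathrm{Mil}}_{d})=\CH_{0}(Y_{L})$ and $H^{d}_{\Zar}(Y_{L},\mathcal{K}^{\mathrm{Mil}}_{d-1})=0$, see \cite{Kat86}, \cite[\S6]{Ros96}. By unramified class field theory \cite{KS83}, $\CH_{0}(Y_{L})/\ell=\pi_{1}^{\mathrm{ab}}(Y_{L})/\ell$ for every prime $\ell$. In particular $\CH_{0}(Y_{L})/p$ is bounded, and Proposition \ref{psi} gives
\begin{equation}\label{crude}
\dim\CH_{0}(X_{L})/p=O([L:\QQ_{p}])\,.
\end{equation}

\begin{thm}\label{surface}
There is a smooth projective surface $S\subset X$ such that $\CH_{0}(S_{L})\rightarrow\CH_{0}(X_{L})$ has divisible cokernel for every finite extension $L/K$.
\end{thm}
\begin{proof}
We lower the dimension one step at a time, so let $d\geq3$. By \cite{Poo04} there are smooth hypersurface sections $D\subset Y$ of every large degree. Lifting the equation gives a smooth divisor $\mathcal{D}\subset\cX$. For large degree, $H^{s}(Y,\Omega^{r}(-mD))=0$ for all $s<d$ and $m\geq1$. The conormal sequence then shows that $H^{0}(Y,\Omega^{r}_{Y})\rightarrow H^{0}(D,\Omega^{r}_{D})$ is injective for $r=1,2$. We claim that $\CH_{0}(\mathcal{D}\otimes L)/\ell\rightarrow\CH_{0}(X_{L})/\ell$ is onto for all $L$ and all primes $\ell$.

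The map $\CH_{0}(D_{L})/\ell\rightarrow\CH_{0}(Y_{L})/\ell$ is onto, by the Lefschetz theorem for $\pi_{1}$. For $\ell\neq p$ this is the claim, since specialisation is an isomorphism on $\CH_{0}/\ell$ \cite{SS10}. For $\ell=p$ we may assume $\zeta\in L$ by a norm argument.

Let $y$ be the generic point of $D_{L}$, let $A=\cO_{\cX_{L},y}$ and let $f\in A$ define $\mathcal{D}_{L}$. Let $H\subset H^{d}_{\Zar}(Y_{L},\cM)$ be generated by the classes $[(Q,\eta),\{f,b_{2},\ldots,b_{d}\}]$, where $Q$ ends at $y$ and $b_{s}\in A[1/p]^{\ast}$. By property (3), $\psi(H)$ is supported on $\mathcal{D}\otimes L$. So it suffices to show that $H$ is everything.

For $q=d-1,d-2$, the boundary map $H^{d-1}(D_{L},\Omega^{q-1}_{D_{L}})\rightarrow H^{d}(Y_{L},\Omega^{q})$ of the residue sequence is Serre dual to restriction of $(d-q)$-forms, hence onto. Thus $H^{d}(Y_{L},\Omega^{q})$ is generated by the classes $[(Q,\eta),d\log f\wedge\omega]$ with $\omega\in\Omega^{q-1}_{y}$. Likewise $\CH_{0}(Y_{L})/p$ is generated by classes $[(Q,\eta),\{f,b_{2},\ldots,b_{d}\}]$ with $b_{s}\in\cO_{Y_{L},y}^{\ast}$. The images of these generators under \eqref{graded} lift to classes in $H^{d}_{\Zar}(Y_{L},U^{m}\cM)$ which map into $H$. We conclude by descending induction on $m$.
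\end{proof}

\subsection{Reduction to weight one}
\ \par

Let $\fT(n)$ be Sato's $p$-adic \'{e}tale Tate twist modulo $p$ on $\cX_{L}$. It is the fibre of the residue map $\tau_{\leq n}Rj_{\ast}\mu_{p}^{\otimes n}\rightarrow i_{\ast}\Omega^{n-1}_{\log}[-n]$, and $\fT(1)=\mathbb{G}_{m}\otimes^{\mathbb{L}}\ZZ/p[-1]$ \cite{Sat07}. We need three results.
\begin{itemize}
\item[-] The finite groups $H^{2d}(\cX_{L},\fT(d))$ and $H^{3}_{Y_{L}}(\cX_{L},\fT(1))$ are dual \cite[Theorem 10.1.1]{Sat07}.
\item[-] The cycle class map $\CH^{d}(\cX_{L})/p\rightarrow H^{2d}(\cX_{L},\fT(d))$ is onto \cite[Theorem 1.3.1]{SS14}.
\item[-] The right kernel of the Brauer-Manin pairing is $\Br(\cX_{L})$ \cite[Theorem 1.1.3]{SS14}.
\end{itemize}
Define
\begin{equation*}
\delta(L)=\dim\ker\left(H^{3}(\cX_{L},\fT(1))\rightarrow H^{3}(X_{L},\mu_{p})\right)\,.
\end{equation*}

\begin{prop}\label{comparison}
We have $\delta(L)-O(f_{L})\leq\kappa(L)\leq\delta(L)+O(1)$.
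\end{prop}
\begin{proof}
Let $r=\dim\Br(X_{L})[p]/\Br(\cX_{L})[p]$ and $h=\dim H^{2d}(\cX_{L},\fT(d))$. Then $\dim\CH_{0}(X_{L})/p=r+\kappa(L)$. Since $\Pic(\cX_{L})=\Pic(X_{L})$, duality and the localisation sequence give $h=r+\delta(L)$. So we must compare $\dim\CH_{0}(X_{L})/p$ with $h$.

The group $\CH_{0}(X_{L})$ is the quotient of $\CH^{d}(\cX_{L})$ by the curves in $Y_{L}$. Their classes lie in the image of the Gysin map from $H^{d-1}(Y_{L},\Omega^{d-1}_{\log})$. The exact sequence $0\rightarrow\Omega^{q}_{\log}\rightarrow\Omega^{q}\rightarrow\Omega^{q}/d\Omega^{q-1}\rightarrow0$ shows that
\begin{equation}\label{log bound}
\dim H^{s}(Y_{L},\Omega^{q}_{\log})=O(f_{L})
\end{equation}
for all $s$ and $q$. This proves the first inequality.

For the second we bound $H^{d}_{\Zar}(Y_{L},\cM)$. We have seen that $\gr^{0}\cM$ contributes $O(1)$. The contribution of $U^{e'}\cM$ is a quotient of the cokernels of $C^{-1}-1:H^{d}(\Omega^{q})\rightarrow H^{d}(\Omega^{q}/d\Omega^{q-1})$ for $q=d-1,d-2$. Here $1$ is a $k_{L}$-linear surjection. After choosing a section, each cokernel is a quotient of $\mathrm{coker}(\sigma-1)$ for a $p$-linear endomorphism $\sigma$ of the target. Its dimension is at most the $k_{L}$-dimension of the target, which does not depend on $L$.

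Each $\gr^{m}M^{d}$ injects into its geometric generic stalk, so the symbol map defines a filtered map $\cM\rightarrow\epsilon_{\ast}M^{d}$, where $\epsilon$ is the projection to the Zariski site. For $0<m<e'$ the sheaf $\gr^{m}M^{d}$ is coherent over $\cO^{p}_{Y_{L}}$, hence $\epsilon_{\ast}$-acyclic. In this range $\gr^{m}\cM\rightarrow\epsilon_{\ast}\gr^{m}M^{d}$ is injective because it is so at $\eta$, and surjective because of $\rho_{m}$. Hence $H^{d}_{\Zar}(U^{1}\cM/U^{e'}\cM)=H^{d}(Y_{L},U^{1}M^{d})$.

Finally, $\mathcal{H}^{d}(i^{\ast}\fT(d))$ is an extension of $\Omega^{d}_{\log}$ by $U^{1}M^{d}$. The group $H^{d-1}(Y_{L},\Omega^{d}_{\log})$ is dual to $H^{2}(Y_{L},\ZZ/p)$ \cite[\S1]{Mil86}, so it is bounded. By proper base change and $\mathrm{cd}_{p}Y_{L}\leq d+1$, the group $H^{d}(Y_{L},\mathcal{H}^{d}(i^{\ast}\fT(d)))$ is a quotient of $H^{2d}(\cX_{L},\fT(d))$. Altogether $\dim H^{d}_{\Zar}(Y_{L},\cM)\leq h+O(1)$, and we apply Proposition \ref{psi}.
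\end{proof}

\section{Formal Brauer groups of finite height}\label{formal}

In this section we assume (T). For a nilpotent $\cO_{K}$-algebra $N$ let $\Phi^{j}(N)=H^{j}(\cX,1+N\otimes\cO_{\cX})$ be the functor of Artin-Mazur \cite{AM77}. Put $\Phi^{j}(L)=\varprojlim_{n}\Phi^{j}(\fm_{L}/p^{n})$ and $\Phi^{j}(\Kb)=\varinjlim_{L}\Phi^{j}(L)$. The following lemma collects standard consequences of (T).

\begin{lemma}\label{AM}
\begin{enumerate}[(i)]
\item Each $\Phi^{j}$ is a formal Lie group over $\cO_{K}$, and $\Phi^{j}(\Kb)[p]$ is finite.
\item If $H^{j}(Y,W\cO_{Y})$ is finitely generated, for instance if $j=1$, then $\Phi^{j}(\Kb)$ is $p$-divisible.
\item Every $p$-torsion line bundle on $Y_{\overline{k}}$ lifts to a $p$-torsion line bundle on some $\cX_{L}$, and $\NS(X_{\Kb})$ has no $p$-torsion.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For $N=x\cO_{K}[x]/x^{n}$, the spectral sequence of the $x$-adic filtration has torsion-free $E_{1}$-terms and degenerates rationally, by the logarithm. So it degenerates, and a basis of $H^{j}(\cX,\cO_{\cX})$ lifts to formal curves $\gamma_{1},\ldots,\gamma_{m}$ in $\Phi^{j}$. Consider $N^{m}\rightarrow\Phi^{j}(N)$, $(x_{s})\mapsto\sum\gamma_{s}(x_{s})$. Let $I\subset N$ be an ideal with $IN=0$, and suppose that these maps are bijective for $N/I$ and all $j$. Then the long exact sequence breaks up into extensions of $\Phi^{j}(N/I)$ by $I\otimes H^{j}(\cX,\cO_{\cX})$, so the maps are bijective for $N$. By induction $\Phi^{j}$ is a formal Lie group. Multiplication by $p$ has invertible Jacobian over $\cO_{K}[[x_{1},\ldots,x_{m}]][1/p]$. Its kernel there is noetherian of dimension zero, so it has finitely many points.

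(ii) The Cartier module of $\Phi^{j}\otimes k$ is $H^{j}(Y,W\cO_{Y})$ \cite[II.4.3]{AM77}. If it is finitely generated then the height is finite, so $p$ is finite flat on $\Phi^{j}$.

(iii) By (i), $\Pic_{\cX/\cO_{K}}$ is smooth along the zero section. Hence the identity components of its fibres form a smooth open subgroup scheme $\Pic^{0}$ \cite[VI$_{\mathrm{B}}$, 3.10]{SGA3}. A $p$-torsion line bundle on $Y_{\overline{k}}$ lies in $\Pic^{0}$ by (T), so it lifts. The $p$-th power of the lift lies in $\Phi^{1}(\Kb)$, and we correct the lift using (ii). A line bundle with $p$-torsion class in $\NS(X_{\Kb})$ specialises into $\Pic^{0}$ by (T), so it lies in $\Pic^{0}$ by openness.
\end{proof}

\begin{prop}\label{upper}
If $H^{2}(Y,W\cO_{Y})$ is finitely generated, then
\begin{equation*}
\delta(L)\leq\dim H^{2}(Y_{L},\Omega^{1}_{\log})+O(1)\,.
\end{equation*}
If $Y$ is Hodge-Witt, the right hand side is bounded.
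\end{prop}
\begin{proof}
Let $\cU_{L}=\ker(i^{\ast}\mathbb{G}_{m}\rightarrow\mathbb{G}_{m,Y_{L}})$ and $\mathcal{C}(L)=R\Gamma(Y_{L},\cU_{L})\otimes^{\mathbb{L}}\ZZ/p[-1]$. Proper base change gives an exact triangle
\begin{equation}\label{triangle}
\mathcal{C}(L)\rightarrow R\Gamma(\cX_{L},\fT(1))\rightarrow R\Gamma(Y_{L},\Omega^{1}_{\log})[-1]\xrightarrow{+1}\,.
\end{equation}
Let $\widehat{\cU}_{L}$ be the analogue of $\cU_{L}$ on the $p$-adic completion of $\cX_{L}$. Both sheaves have $p$-torsion $\mu_{p}$. They agree modulo $p$, because sections congruent to $1$ modulo $p^{3}$ are locally $p$-th powers in both. So $\mathcal{C}(L)=\mathcal{P}(L)\otimes^{\mathbb{L}}\ZZ/p[-1]$, where $\mathcal{P}(L)=R\Gamma(Y_{L},\widehat{\cU}_{L})$ has cohomology groups $\Phi^{j}(L)$. We get exact sequences
\begin{equation*}
0\rightarrow\Phi^{j-1}(L)/p\rightarrow H^{j}(\mathcal{C}(L))\rightarrow\Phi^{j}(L)[p]\rightarrow0\,.
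\end{equation*}
Thus the image of $\Phi^{2}(L)/p$ in $H^{3}(\cX_{L},\fT(1))$ has codimension at most $\dim\Phi^{3}(\Kb)[p]+\dim H^{2}(Y_{L},\Omega^{1}_{\log})$. It remains to bound the kernel of $\Phi^{2}(L)/p\rightarrow H^{3}(X_{L},\mu_{p})$.

Let $\mathcal{C}(\Kb)=\varinjlim_{L}\mathcal{C}(L)$. By Lemma \ref{AM}\,(ii), $H^{2}(\mathcal{C}(\Kb))=\Phi^{2}(\Kb)[p]$. The resulting map
\begin{equation*}
\iota:\Phi^{2}(\Kb)[p]\rightarrow\varinjlim_{L}H^{2}(\cX_{L},\fT(1))\rightarrow H^{2}(X_{\Kb},\mu_{p})
\end{equation*}
is injective. For the first arrow this follows from \eqref{triangle} and Lemma \ref{AM}\,(iii), as $H^{0}(Y_{\overline{k}},\Omega^{1}_{\log})=\Pic(Y_{\overline{k}})[p]$. For the second it follows from $\Pic(\cX_{L})=\Pic(X_{L})$ and $\Br(\cX_{L})\subset\Br(X_{L})$.

Our constructions are functorial in $L$, so we have a factorisation
\begin{equation*}
\mathcal{C}(L)\rightarrow R\Gamma(L,\mathcal{C}(\Kb))\rightarrow R\Gamma(L,R\Gamma(X_{\Kb},\mu_{p}))=R\Gamma(X_{L},\mu_{p})\,.
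\end{equation*}
In both Hochschild-Serre spectral sequences $E_{2}^{1,2}=E_{\infty}^{1,2}$, since $\mathrm{cd}_{p}L=2$. An element $x\in\Phi^{2}(L)/p$ dies in $H^{3}(\mathcal{C}(\Kb))$, because $\Phi^{2}(\Kb)$ is $p$-divisible. So it has a class in $H^{1}(L,\Phi^{2}(\Kb)[p])$. By naturality along $\mathcal{P}\leftarrow\tau_{\leq2}\mathcal{P}\rightarrow\Phi^{2}[-2]$, this is up to sign the Kummer class of $x$, which is non-zero if $x\neq0$. Hence the kernel we want injects into the kernel of $H^{1}(L,\iota)$. The latter is a quotient of $H^{0}(L,\mathrm{coker}\,\iota)$, so it is bounded.

For the last assertion, $R\Gamma(Y_{L},\Omega^{1}_{\log})$ is the fibre of $1-F$ on $R\Gamma(Y_{L},W\Omega^{1})\otimes^{\mathbb{L}}\ZZ/p$ \cite[I.5.7]{Ill79}. If $Y$ is Hodge-Witt, the cohomology groups of this complex have finite length over $W(k_{L})$, independent of $L$. On a module of length $m$, the kernel and cokernel of $1-F$ have order at most $p^{m}$.
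\end{proof}

\section{Vanishing cycles attached to non-closed one-forms}\label{infinite}

In this section we assume that $\zeta\in K$ and that $H^{2}(Y,W\cO_{Y})$ is not finitely generated. We do not assume (T). Let $B_{1}\subset B_{2}\subset\cdots\subset Z_{2}\subset Z_{1}\subset Z_{0}=\Omega^{1}_{Y}$ be the iterated boundaries and cycles of \cite[0.2.2]{Ill79}. There is an exact sequence \cite{Ser58}
\begin{equation}\label{Serre}
0\rightarrow W_{n}\cO_{Y}\xrightarrow{F}W_{n}\cO_{Y}\xrightarrow{F^{n-1}d}B_{n}\rightarrow0\,.
\end{equation}
In particular, $B_{n}$ is locally generated as a group by the forms $a^{p^{s}}d\log a$ with $a$ a unit and $0\leq s<n$.

\begin{lemma}\label{form}
There are $n\geq1$ and $\omega\in H^{0}(Y,\Omega^{1}_{Y}/B_{n})$ with $d\omega\neq0$.
\end{lemma}
\begin{proof}
The pro-$p$ group $H=H^{2}(Y,W\cO_{Y})$ has $H/VH$ finite. As $p=VF$ and $H$ is not finitely generated, $H/FH=\varprojlim_{n}H^{2}(W_{n}\cO_{Y})/F$ is infinite. So the cokernel of $F$ on the finite group $H^{2}(W_{n}\cO_{Y})$ is unbounded in $n$, and hence so is the kernel. By \eqref{Serre}, $H^{1}(Y,B_{n})$ is unbounded, and therefore so is $H^{0}(Y,\Omega^{1}_{Y}/B_{n})$. Since $Z_{n}/B_{n}\cong\Omega^{1}_{Y}$, for some $n$ there is a section $\omega'$ of $\Omega^{1}_{Y}/B_{n}$ outside $Z_{n}/B_{n}$. Let $s<n$ be maximal with $\omega'\in Z_{s}/B_{n}$. Then $C^{s}\omega'\in H^{0}(Y,\Omega^{1}_{Y}/B_{n-s})$ is not closed.
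\end{proof}

Let $\pi$ be a uniformiser of $K$ and $e=v_{L}(\pi)$. Then $e\leq v_{L}(\lambda)=e'/p$. In the next lemma the lifts $\tilde{a},\tilde{b}$ are taken \'{e}tale locally on $\cX$, not on $\cX_{L}$.

\begin{lemma}\label{sigma}
Let $z\in L$ with $-e\leq v_{L}(z)<0$. There is a map $\sigma_{z}:\Omega^{1}\rightarrow M^{2}$ of \'{e}tale sheaves on $Y_{L}$ with
\begin{equation*}
\sigma_{z}(a\,d\log b)=\{1+\lambda^{p}z\tilde{a},\tilde{b}\}\,.
\end{equation*}
If $z$ is a $p^{n}$-th power in $L$, then $\sigma_{z}$ kills $B_{n}$.
\end{lemma}
\begin{proof}
Put $\varpi=\lambda^{p}z$, so that $v_{L}(\varpi)\geq e'-e\geq e'/2$. The lifts are unique modulo $\pi$ and $U^{e'}M^{2}=0$. So the symbol is independent of the lifts, additive in $a$ and multiplicative in $b$. For a unit $a$ the Steinberg relation gives
\begin{equation*}
\{1+\varpi\tilde{a},\tilde{a}\}=-\{1+\varpi\tilde{a},-\varpi\}\,,
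\end{equation*}
and the right hand side is additive in $a$. By the presentation of $\Omega^{1}$ in \cite[Lemma 4.2]{BK86}, $\sigma_{z}$ exists. If $z$ is a $p$-th power then so is $\varpi$, and the formula gives $\sigma_{z}(da)=0$. (For $p=2$, note that $-1=1+\lambda$ and $v_{L}(\varpi\lambda)\geq e'$.)

Now let $z=w^{p}$. From $p\equiv-\lambda^{p-1}$ modulo $\lambda^{p}$ and $v_{L}(w)\geq-v_{L}(\lambda)/p$ we get
\begin{equation*}
(1+\lambda w\tilde{a})^{p}\equiv1+\lambda^{p}(z\tilde{a}^{p}-w\tilde{a})\pmod{\lambda^{p}}\,.
\end{equation*}
Hence $\sigma_{z}(a^{p}d\log b)=\sigma_{w}(a\,d\log b)$. For $z=x^{p^{n}}$ and $s<n$, iterating gives $\sigma_{z}(a^{p^{s}}d\log a)=\sigma_{x^{p^{n-s}}}(da)=0$.
\end{proof}

\begin{prop}\label{lower}
With $n$ as in Lemma \ref{form}, $\delta(L)\geq f_{L}\lfloor e/p^{n}\rfloor-O(1)$.
\end{prop}
\begin{proof}
Let $c$ run through lifts of an $\mathbb{F}_{p}$-basis of $k_{L}$, and let $1\leq s\leq e/p^{n}$. Lemma \ref{sigma} gives $f_{L}\lfloor e/p^{n}\rfloor$ global sections $\sigma_{z}(\omega)$ of $M^{2}$, where $z=(ct^{-s})^{p^{n}}$. Consider a non-trivial $\mathbb{F}_{p}$-linear combination of them, and let $s$ be the largest exponent which occurs. The combination lies in $U^{m}M^{2}$ for $m=e'-p^{n}s$, and $0<m<e'$, $p\mid m$. Its class in $\gr^{m}M^{2}=\Omega^{1}/Z^{1}\oplus\cO/\cO^{p}$ is $(c'\omega,0)$ with $c'\in k_{L}^{\ast}$. This is non-zero because $d\omega\neq0$. The same holds over any finite extension $L'/L$, with $m$ multiplied by the ramification index.

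So our sections are linearly independent in $\varinjlim_{L'}H^{0}(Y_{L'},M^{2})$. The map from $H^{2}(X_{L},\mu_{p})$ to this colimit factors through the finite group $H^{2}(X_{\Kb},\mu_{p})$. Therefore the cokernel of $H^{2}(X_{L},\mu_{p})\rightarrow H^{0}(Y_{L},M^{2})$ has dimension at least $f_{L}\lfloor e/p^{n}\rfloor-O(1)$.

This map factors through $H^{3}_{Y_{L}}(\cX_{L},\fT(1))$, in which the image of $H^{2}(X_{L},\mu_{p})$ has codimension $\delta(L)$. The cohomology sheaves of $Ri^{!}\fT(1)$ in degrees $\leq3$ are $\ZZ/p$ in degree $2$ and $M^{2}$ in degree $3$. So the cokernel of $H^{3}_{Y_{L}}(\cX_{L},\fT(1))\rightarrow H^{0}(Y_{L},M^{2})$ embeds in the bounded group $H^{2}(Y_{L},\ZZ/p)$. The proposition follows.
\end{proof}

\section{Growth of the kernel of the cycle class map}

We return to an arbitrary $K$ and assemble the estimates.

\begin{thm}\label{main}
There are constants $a,c>0$, depending only on $\cX$, such that the following holds for all finite extensions $L/K$.
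\begin{enumerate}[a)]
\item We have $\kappa(L)\leq c[L:\QQ_{p}]$. If $H^{2}(Y,W\cO_{Y})$ is not finitely generated and $\mu_{p}\subset L$, then $\kappa(L)\geq a[L:\QQ_{p}]-cf_{L}$.
\item Assume {\rm(T)}. If $H^{2}(Y,W\cO_{Y})$ is finitely generated then $\kappa(L)\leq cf_{L}$. If $Y$ is Hodge-Witt then $\kappa(L)\leq c$.
\end{enumerate}
\end{thm}
\begin{proof}
As $[L(\zeta):L]$ divides $p-1$, we have $\kappa(L)\leq\kappa(L(\zeta))$. The hypotheses are stable under base change, so we may assume $\zeta\in K$. The upper bound in a) is \eqref{crude}. The lower bound follows from Propositions \ref{comparison} and \ref{lower}, since $f_{L}e=[L:\QQ_{p}]/e(K/\QQ_{p})$. Part b) follows from Propositions \ref{comparison} and \ref{upper} together with \eqref{log bound}.
\end{proof}

A surface is Hodge-Witt if and only if $H^{2}(W\cO)$ is finitely generated \cite{Nyg79}, \cite[II.3]{Ill79}. So for $d=2$, under (T), $\kappa(L)$ is bounded if and only if $Y$ is Hodge-Witt.

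\begin{cor}\label{Albanese}
If {\rm(T)} holds and $Y$ is Hodge-Witt, then $T(X_{L})/p$ is bounded.
\end{cor}
\begin{proof}
The kernel of $T(X_{L})/p\rightarrow\CH_{0}(X_{L})/p$ is a subquotient of $\mathrm{Alb}_{X}(L)[p]$, so it is bounded. Let $B\subset\Br(X_{L})$ be the group of algebraic classes whose image in $H^{1}(L,\Pic(X_{\Kb}))$ comes from $H^{1}(L,\Pic^{0}_{X})$. On cycles of degree zero, these classes pair through the Albanese map and the Tate pairing. So they annihilate $T(X_{L})$. The group $\Br(X_{L})/B$ is an extension of a subgroup of $\Br(X_{\Kb})$ by a subgroup of $H^{1}(L,\NS(X_{\Kb}))$. Its $p$-torsion is bounded, since $\NS(X_{\Kb})$ has no $p$-torsion by Lemma \ref{AM}\,(iii) and Galois acts on it through a finite group. Hence $\dim T(X_{L})/p\leq\kappa(L)+O(1)$.
\end{proof}

\begin{cor}\label{abelian}
Let $A/K$ be an abelian variety of dimension $g\geq2$ with good reduction $Y$. The following are equivalent:
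\begin{enumerate}[(i)]
\item the order of $T(A_{L})/p$ is bounded for $L/K$ finite;
\item $T(A_{E})/p$ is finite for every algebraic extension $E/K$;
\item $Y$ has $p$-rank at least $g-1$.
\end{enumerate}
\end{cor}
\begin{proof}
If (iii) holds then $Y$ is Hodge-Witt \cite[6.3.16]{Ill83}, and Corollary \ref{Albanese} gives (i). Passing to the colimit, (i) implies (ii).

Assume (ii). Let $E$ be an infinite, totally and tamely ramified extension of $K(\zeta)$, and let $K(\zeta)\subset L\subset E$ be finite. By Tate duality, a cycle orthogonal to $\Br(A_{L})[p]$ has trivial degree and trivial Albanese image modulo $p$. The Albanese map of $A_{L}$ is onto, so $\kappa(L)\leq\dim T(A_{L})/p$. By a norm argument this is at most $\dim T(A_{E})/p$. Theorem \ref{main}\,a) now shows that $H^{2}(Y,W\cO_{Y})$ is finitely generated.

So $\Phi^{2}\otimes k$ is a $p$-divisible formal group of dimension $g(g-1)/2$. Its Cartier module is isogenous to the part of $H^{2}_{\mathrm{cris}}(Y)=\bigwedge^{2}H^{1}_{\mathrm{cris}}(Y)$ with slopes $\nu<1$ \cite[II.3]{Ill79}, so its dimension is $\sum_{\nu<1}(1-\nu)$. Write the slopes of $H^{1}_{\mathrm{cris}}(Y)$ as $(1\pm b_{r})/2$ with $1\geq b_{1}\geq\cdots\geq b_{g}\geq0$. Then
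\begin{equation*}
\frac{g(g-1)}{2}=\sum_{r<s}\left(\frac{b_{r}+b_{s}}{2}+\frac{b_{r}-b_{s}}{2}\right)=\sum_{r}(g-r)b_{r}\,.
\end{equation*}
This forces $b_{1}=\cdots=b_{g-1}=1$, which is (iii).
\end{proof}

\begin{rem}
The surface in Theorem \ref{surface} cannot be replaced by a curve, even when $\kappa$ is bounded. Let $\cX$ be an abelian scheme with ordinary reduction. Over a large enough $L$ there are two $\mu_{p}$-torsors on $\cX_{L}$ whose classes in $H^{0}(Y_{L},\Omega^{1}_{\log})$ have non-zero wedge product. Their cup product $\alpha\in\Br(X_{L})[p]$ is non-zero in $\gr^{0}M^{2}$ over every finite $L'/L$ (compare \cite{BN23}). So $\alpha\notin\Br(\cX_{L'})$, and $\alpha$ defines a non-zero character of $\CH_{0}(X_{L'})/p$ by \cite[Theorem 1.1.3]{SS14}. By Tsen's theorem, $\alpha$ vanishes on the normalisation of any given curve once $L'$ is large.
\end{rem}

\begin{thebibliography}{KEW16}
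\bibitem[AM77]{AM77} M. Artin, B. Mazur, \emph{Formal groups arising from algebraic varieties}, Ann. Sci. \'{E}c. Norm. Sup\'{e}r. 10 (1977).
\bibitem[BK86]{BK86} S. Bloch, K. Kato, \emph{$p$-adic \'{e}tale cohomology}, Publ. Math. IH\'{E}S 63 (1986).
\bibitem[BN23]{BN23} M. Bright, R. Newton, \emph{Evaluating the wild Brauer group}, Invent. Math. 234 (2023).
\bibitem[CT95]{CT95} J.-L. Colliot-Th\'{e}l\`{e}ne, \emph{L'arithm\'{e}tique du groupe de Chow des z\'{e}ro-cycles}, J. Th\'{e}or. Nombres Bordeaux 7 (1995).
\bibitem[EW16]{EW16} H. Esnault, O. Wittenberg, \emph{On the cycle class map for zero-cycles over local fields}, Ann. Sci. \'{E}c. Norm. Sup\'{e}r. 49 (2016).
\bibitem[GH]{GH} E. Gazaki, T. Hiranouchi, \emph{Divisibility results for zero-cycles}, arXiv:2004.05255.
\bibitem[GL]{GL} E. Gazaki, I. Leal, \emph{Zero-cycles on a product of elliptic curves over a $p$-adic field}, arXiv:1802.03823.
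\bibitem[Ill79]{Ill79} L. Illusie, \emph{Complexe de de Rham-Witt et cohomologie cristalline}, Ann. Sci. \'{E}c. Norm. Sup\'{e}r. 12 (1979).
\bibitem[Ill83]{Ill83} L. Illusie, \emph{Finiteness, duality, and K\"{u}nneth theorems in the cohomology of the de Rham Witt complex}, in Lecture Notes in Math. 1016 (1983).
\bibitem[Kat86]{Kat86} K. Kato, \emph{Milnor $K$-theory and the Chow group of zero cycles}, in Contemp. Math. 55 (1986).
\bibitem[Kat89]{Kat89} K. Kato, \emph{Swan conductors for characters of degree one in the imperfect residue field case}, in Contemp. Math. 83 (1989).
\bibitem[KS83]{KS83} K. Kato, S. Saito, \emph{Unramified class field theory of arithmetical surfaces}, Ann. of Math. 118 (1983).
\bibitem[KS86]{KS86} K. Kato, S. Saito, \emph{Global class field theory of arithmetic schemes}, in Contemp. Math. 55 (1986).
\bibitem[KEW16]{KEW16} M. Kerz, H. Esnault, O. Wittenberg, \emph{A restriction isomorphism for cycles of relative dimension zero}, Camb. J. Math. 4 (2016).
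\bibitem[L\"{u}d19]{Lud19} M. L\"{u}ders, \emph{Algebraization for zero-cycles and the $p$-adic cycle class map}, Math. Res. Lett. 26 (2019).
\bibitem[L\"{u}d]{Lud24} M. L\"{u}ders, \emph{On the relative Gersten conjecture for Milnor $K$-theory in the smooth case}, arXiv:2010.02622.
\bibitem[Mil86]{Mil86} J. S. Milne, \emph{Values of zeta functions of varieties over finite fields}, Amer. J. Math. 108 (1986).
\bibitem[NG26]{NG26} \emph{Non-injective Galois symbols for products of elliptic curves over $p$-adic fields}, preprint, arXiv:2612.13266.
\bibitem[Nyg79]{Nyg79} N. Nygaard, \emph{Closedness of regular $1$-forms on algebraic surfaces}, Ann. Sci. \'{E}c. Norm. Sup\'{e}r. 12 (1979).
\bibitem[Poo04]{Poo04} B. Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. 160 (2004).
\bibitem[RS00]{RS00} W. Raskind, M. Spiess, \emph{Milnor $K$-groups and zero-cycles on products of curves over $p$-adic fields}, Compositio Math. 121 (2000).
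\bibitem[Ros96]{Ros96} M. Rost, \emph{Chow groups with coefficients}, Doc. Math. 1 (1996).
\bibitem[SS10]{SS10} S. Saito, K. Sato, \emph{A finiteness theorem for zero-cycles over $p$-adic fields}, Ann. of Math. 172 (2010).
\bibitem[SS14]{SS14} S. Saito, K. Sato, \emph{Zero-cycles on varieties over $p$-adic fields and Brauer groups}, Ann. Sci. \'{E}c. Norm. Sup\'{e}r. 47 (2014).
\bibitem[Sat07]{Sat07} K. Sato, \emph{$p$-adic \'{e}tale Tate twists and arithmetic duality}, Ann. Sci. \'{E}c. Norm. Sup\'{e}r. 40 (2007).
\bibitem[Ser58]{Ser58} J.-P. Serre, \emph{Sur la topologie des vari\'{e}t\'{e}s alg\'{e}briques en caract\'{e}ristique $p$}, Symposium internacional de topolog\'{i}a algebraica (1958).
\bibitem[SGA3]{SGA3} M. Demazure, A. Grothendieck, \emph{Sch\'{e}mas en groupes I}, Lecture Notes in Math. 151 (1970).
\bibitem[Sti85]{Sti85} J. Stienstra, \emph{Cartier-Dieudonn\'{e} theory for Chow groups}, J. Reine Angew. Math. 355 (1985).
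\end{thebibliography}
\end{document}
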